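\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm,a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{proposition}[Thm]{Proposition}
\newtheorem{lemma}[Thm]{Lemma}
\newtheorem{corollary}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[Thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\be}{\mathbf e}
\newcommand{\bi}{\mathbf i}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Av}{Av}

\begin{document}

\title[Unified invariants for all simple Lie algebras]{Unified quantum invariants of rational homology 3--spheres\\ for all simple Lie algebras}
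\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie algebra, $M$ a rational homology 3--sphere with $|H_1(M,\Z)|=b$, and $L\subset M$ a colored link. We show that the Witten--Reshetikhin--Turaev $\g$ invariants of $(M,L)$, normalized by a Gauss sum, are the values of a single element of the Habiro ring with $b$ inverted. This holds for the simply connected and for the projective theory, and the order of the root of unity may be even or share factors with $b$. We also prove that the invariant of an arbitrary closed 3--manifold with a colored link is an algebraic integer, for every $\g$ and every root of unity at which the theory is modular.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background}
The Witten--Reshetikhin--Turaev (WRT) invariant of a 3--manifold depends on a simple Lie algebra $\g$ and on a root of unity, and its definition treats each root separately. Habiro \cite{H3} discovered that for $\g=sl_2$ and an integral homology sphere, all these numbers are values of one element of the ring $\varprojlim \Z[q]/((q;q)_n)$, where $(q;q)_n=\prod_{j=1}^n(1-q^j)$.

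His theorem has been extended in two directions. The first keeps $\g=sl_2$ and allows $b=|H_1(M,\Z)|$ to be any finite number. Le \cite{Le2} treated roots of order prime to $b$. Beliakova, B\"uhler and Le \cite{BBL} removed this condition for the $SO(3)$ invariant and admitted links with odd colors, and B\"uhler \cite{Bu} added the $SU(2)$ invariant. These proofs rest on a $q$--series identity of Andrews and are tied to rank one. The same restriction to $sl_2$ applies to the recent work \cite{So}, which uses a different target ring. In the second direction, Habiro and Le \cite{HL} allow every $\g$, but only integral homology spheres.

Even the weaker question, whether each WRT invariant is an algebraic integer, has to our knowledge been answered only in special cases: for $sl_2$ \cite{BCL}, for projective invariants at roots of prime order \cite{MW,Le1}, and for integral homology spheres \cite{HL}.

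\subsection*{Results}
Let $Y\subset X$ be the root and weight lattices of $\g$. Put $D=|X/Y|$ and $s=q^{1/2D}$. Fix $\Lambda=X$ (the simply connected theory) or $\Lambda=Y$ (the projective theory). Links are colored by simple modules with weights in $\Lambda$. The invariant $\tau_{M,L}(\zeta)$ is defined at the \emph{admissible} roots of unity $s=\zeta$, which are recalled in Section \ref{defs}.

For a positive integer $b$ set
\[
\cH_b:=\varprojlim_n\ \Z[1/b][s]/((s;s)_n).
\]
A root of unity factors uniquely as $\zeta=\zeta_b\zeta'$, where the order of $\zeta_b$ divides a power of $b$ and the order of $\zeta'$ is prime to $b$. If $|H_1(M,\Z)|$ divides a power of $b$, we put
\[
\tau'_{M,L}(\zeta):=\tau_{M,L}(\zeta)/a_M(\zeta').
\]
Here $a_M$ is the abelian Gauss sum \eqref{aM}. It has modulus one, and it is a sign if $\zeta'$ has odd order.

\begin{Thm}\label{main}
Let $\g$ be any simple Lie algebra, $M$ a rational homology 3--sphere such that $|H_1(M,\Z)|$ divides a power of $b$, and $L\subset M$ a colored framed link. There is an invariant $I_{M,L}\in\cH_b$ such that
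\[
\ev_\zeta(I_{M,L})=\tau'_{M,L}(\zeta)\qquad\text{for every admissible }\zeta .
\]
\end{Thm}

The ring $\cH_b$ is a product of factors indexed by the order of $\zeta_b$. The invariant is unique on each factor that has an admissible root, and we take it to be $0$ on the others. For $\Lambda=Y$ no fractional power of $q$ is needed, but $b$ does have to be inverted (Remark \ref{sharp}). Up to normalization, Theorem \ref{main} contains the main theorems of \cite{BBL} and \cite{HL}, and its proof uses neither of them.

Theorem \ref{main} leaves room for denominators of the values at primes dividing $b$, and it does not apply when $H_1$ is infinite. The next result deals with both points.

\begin{Thm}\label{integral}
Suppose that $\zeta$ is admissible and that the fusion category of $(\g,\Lambda,\zeta)$ is modular, or modularizable in the sense of \cite{Br}. Then $\tau_{M,L}(\zeta)$ is an algebraic integer for every closed oriented 3--manifold $M$ and every colored framed link $L\subset M$.
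\end{Thm}

The hypothesis holds in the two standard families. Let $r$ be the order of $\zeta^{2D}$ and $d\in\{1,2,3\}$ the ratio of the squared root lengths. The category is modular if $\Lambda=X$, $d\mid r$ and $\zeta$ has order $2Dr$ \cite{BK}, and if $\Lambda=Y$ and $r$ is prime to $dD$ \cite{Le1}. We do not prove Theorem \ref{integral} for categories that are not modularizable.

Both \cite{BBL} and \cite{HL} ask what the Le--Murakami--Ohtsuki (LMO) invariant knows about the WRT invariants of a rational homology sphere.

\begin{corollary}\label{LMO}
For every $\g$, the LMO invariant of $M$ and the number $b=|H_1(M,\Z)|$ determine the projective WRT invariant of $M$ whenever $r$ is odd and prime to $b$.
\end{corollary}

Coprimality cannot be dropped. The lens spaces $L(25,6)$ and $L(25,11)$ have the same LMO invariant \cite{BNL} but different $SO(3)$ invariants when $(r,25)=5$ \cite{LL}.

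Our method for Theorem \ref{main} is to measure orders of vanishing at one root of unity at a time, using valuations defined by the Hopf link. The Laplace transform of \cite{BBlL} is then a fractional power of the ribbon twist, times a harmless factor. Integer powers of the twist are easy to estimate, and the estimate passes to fractional powers by polynomial interpolation. This takes the place of Andrews' identity.

Several ideas are borrowed. Working half way between two integral forms is the idea behind the core subalgebra of \cite{HL}. Borromean tangles and commutators are used as in \cite{H2}, colored knots in lens spaces as in \cite{BBL}, and connected sums of many copies of $M$ as in \cite{BCL}. In Theorem \ref{integral} traces are controlled through eigenvalues, as in \cite{MW,Le1}. We also recall that Godfard has studied integrality of quantum representations of mapping class groups by Hodge theory. Our argument is elementary and does not use that work.

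\subsection*{Plan of the paper}
Section \ref{defs} fixes notation and states an estimate for link invariants. Section \ref{strategy} derives Theorem \ref{main} from this estimate and four auxiliary results, which are proved in Sections \ref{cyc}--\ref{laplace}. Corollary \ref{LMO} is proved in Section \ref{cyc} and Theorem \ref{integral} in Section \ref{openbook}. The estimate itself is proved in the Appendix.

\section{Quantum (WRT) invariants}\label{defs}

\subsection{Notations and conventions}
Short roots satisfy $(\alpha,\alpha)=2$, and $\lambda^2$ means $(\lambda,\lambda)$. Thus $(X,Y)\subset\Z$ and $D(X,X)\subset\Z$. We write $W$ for the Weyl group, $\alpha_k$ and $\omega_k$ for the simple roots and fundamental weights, and $\rho=\sum\omega_k$. Note that $2\rho\in Y$. Let $\kk=\Z[s^{\pm1}]$. A \emph{cyclotomic product} is a product of cyclotomic polynomials in $s$.

Let $X_+$ be the set of strictly dominant weights. For $\lambda\in X_+$, let $V_\lambda$ be the Weyl module of highest weight $\lambda-\rho$. Put
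\[
\delta_\lambda(q^\mu)=\sum_{w\in W}\sgn(w)\,q^{(w\lambda,\mu)},\qquad \delta=\delta_\rho .
\]
The module $V_\lambda$ has character $\chi_\lambda=\delta_\lambda/\delta$, quantum dimension $d_\lambda=\delta(q^\lambda)/\delta(q^\rho)$ and twist $\theta_\lambda=q^{(\lambda^2-\rho^2)/2}$. The positive Hopf link has invariant $\delta_\lambda(q^\mu)/\delta(q^\rho)$. The characters span the ring $R=\Z[X]^W$. The mean value of a periodic function is denoted by $\Av$.

\subsection{Definition of the WRT invariant}
Let $\zeta$ be a root of unity, $\xi=\zeta^{2D}$, and $r$ the order of $\xi$. Fractional powers of $\xi$ are read as powers of $\zeta$. Put
\[
\Gamma_\pm(\zeta)=\Av_{\lambda\in\rho+\Lambda}\zeta^{\pm D\lambda^2}.
\]
We call $\zeta$ \emph{admissible} if $\Gamma_+(\zeta)\ne0$ and $r>(\alpha,\rho)$ for every root $\alpha$.

The Kirby color $\Omega$ is the mean of $d_\lambda\chi_\lambda$ over those $\lambda=\sum n_k\omega_k\in\rho+\Lambda$ with $1\le n_k\le 2Dr$. Completing the square shows that the $\pm1$--framed unknot colored by $\Omega$ has the value
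\begin{equation}\label{Fpm}
F_\pm=(\mp1)^{\#\{\alpha>0\}}\,|W|\,\zeta^{\mp3D\rho^2}\,\Gamma_\pm(\zeta)/\delta(\xi^\rho).
\end{equation}
Present $M$ by surgery on a link whose linking matrix $B$ has $\sigma_+$ positive, $\sigma_-$ negative and $\sigma_0$ zero eigenvalues. Color this link by $\Omega$, and let $F$ be the invariant of its union with $L$ at $s=\zeta$. Then (see \cite{Tu,Le1,HL})
\[
\tau_{M,L}(\zeta)=F\,F_+^{-\sigma_+}F_-^{-\sigma_-}\mathcal D^{-\sigma_0},\qquad \mathcal D^2=F_+F_- .
\]

\subsection{Gauss sums}\label{gauss}
Let $f$ be a quadratic function on a coset of a lattice, with values in the roots of unity. Expanding $|\Av f|^2$ shows that it is the inverse of the index of the radical if $f$ is invariant under the radical, and is zero otherwise. In particular, $\Gamma_+(\eta)\ne0$ if and only if $\lambda\mapsto\eta^{D\lambda^2}$ on $\rho+\Lambda$ is invariant under
\[
\Lambda^\perp=\{y\in\Lambda\mid \eta^{2D(y,\Lambda)}=1\}.
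\]

Suppose that $\Gamma_+(\eta)\neq0$ and that the order $n$ of $\eta$ is prime to $\det B\neq 0$. Let $B$ have size $m$, and choose $e\in\Z^m$ with $Be\equiv\operatorname{diag}B\pmod 2$. Define
\begin{equation}\label{aM}
a_M(\eta)=a_B(\eta):=\Gamma_+(\eta)^{-\sigma_+}\Gamma_-(\eta)^{-\sigma_-}\Av_{\lambda\in\rho e+\Lambda^m}\eta^{D(\lambda,B\lambda)} .
\end{equation}
The choice of $e$ does not matter. If $n$ is even, then $e$ is unique modulo $2$. If $n$ is odd, then $\rho\in\Lambda+nX$, and the coset may be replaced by $\Lambda^m$. The number \eqref{aM} is unchanged by Kirby moves and is multiplicative under connected sum. The function being averaged is invariant under its radical $(\Lambda^\perp)^m$, so $|a_M|=1$.

For odd $n$ we can diagonalize $B$ and $\Lambda$ modulo $n$. This gives $\Gamma_+(\eta)\ne0$ and $a_M(\eta)=\epsilon(|H_1(M,\Z)|)$, where $\epsilon$ is a quadratic character modulo $n$ that does not depend on $M$. For a large prime $n$, it is the Legendre symbol raised to the rank of $\g$.

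\subsection{Bottom tangles}
Let $U$ be Lusztig's integral quantum group over $\kk$, with $R$--matrix $\cR$ and antipode $S$. From now on a \emph{lattice} of class $\kappa\in X/Y$ is an integrable $U$--module which is free of finite rank over the ground ring and has all its weights in $\kappa$. Braiding, twist and duality are defined on lattices.

Let $\cO=\bigoplus_\kappa\cO_\kappa$ be the span of the matrix coefficients of lattices \cite{Lu2}. With the coadjoint action, all of whose weights lie in $Y$, it is the coend of \cite{Ly}. We regard $\chi_\lambda$ as an invariant element of $\cO$.

A bottom tangle \cite{H2} is a framed tangle of arcs in a cube, each arc having two adjacent ends on the bottom. A bottom tangle $T$ with $n$ arcs defines an invariant $n$--linear form $J_T$ on $\cO$ with values in $\kk$. Its values on characters are the colored invariants of the closure of $T$. Joining two adjacent arcs corresponds to composing with the coproduct $\Delta$ of $\cO$. The clasp, whose closure is the negative Hopf link, gives the \emph{Hopf pairing}
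\[
\omega(x,y)=(x\otimes y\circ S)(\cR_{21}\cR),\qquad \omega(\chi_\lambda,\chi_\mu)=d_\mu\,\chi_\lambda(q^{-\mu})=d_\lambda\,\chi_\mu(q^{-\lambda}).
\]
When strands cross a surface bounded by an arc, we add up their classes with signs. The signs are fixed by letting the second arc of the clasp count positively.

An invariant linear form $Z$ on $\cO$ is determined by its \emph{eigenvalues} $Z(\lambda)$, defined by $Z(\chi_\lambda)=d_\lambda Z(\lambda)$. The product $(Z\otimes Z')\circ\Delta$ multiplies eigenvalues.

\subsection{Valuations at a root of unity}
Let $\zeta$ be any root of unity, admissible or not. We substitute $s=\zeta e^{h/2D}$, so that $q=\xi e^h$, and work over $A=\C[[h]]$ and $K=\C((h))$. The order of vanishing in $h$ is written $\ord$ or $\ord_\zeta$. For $x\in\cO_K=\cO\otimes K$ put
\[
\nu(x)=\max\{n\mid x\in h^n\cO_A\},\qquad
\nu_\kappa(x)=\min_{y\in\cO_\kappa}\ord\omega(x,y),\qquad
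\nu_*(x)=\min_\kappa\nu_\kappa(x).
\]
Then $\nu\le\nu_*\le\nu_\kappa$. These numbers are finite for $x\ne0$ by Lemma \ref{smith} below. For each of these valuations, $\B(\cdot)$ denotes the ball where it is non--negative.

\begin{lemma}\label{balls}
\begin{itemize}
\item[(a)] Each ball is a submodule, and meets every finite dimensional submodule of $\cO_K$ in a lattice of class $0$.
\item[(b)] An arc colored by an element of $\B(\nu_\kappa)$, which encircles strands colored by lattices of total class $\kappa$, acts on them integrally. Exchanging the two arguments of $\omega$ does not change $\nu_*$.
\item[(c)] The coproduct maps $\B(\nu)$ into $\B(\nu)^{\otimes2}$, $\B(\nu_*)$ into $\B(\nu_*)^{\otimes2}$, and $\B(\nu_{\kappa+\kappa'})$ into $\B(\nu_\kappa)\otimes\B(\nu_{\kappa'})$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $\omega$ is invariant and $\cO_\kappa$ is a submodule. The first claim of (b) is the definition of $\nu_\kappa$ when the arc is placed as the first arc of the clasp. Any other position, including that of the second arc, differs from this one by braidings, twists and dualities. These preserve lattices, so (b) follows from (a).

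For (c), note that a tensor lies in $\B(\nu_\kappa)\otimes\B(\nu_{\kappa'})$ exactly when it pairs integrally with $\cO_\kappa\otimes\cO_{\kappa'}$. Encircling $E$ and $E'$ with the two factors of $\Delta x$ is the same as encircling $E\otimes E'$ with $x$. This proves the claims on $\nu_\kappa$ and $\nu_*$. The claim on $\nu$ is clear.
\end{proof}

Suppose each argument of a multilinear form $J$ is given a pair $(\nu'_j,\nu''_j)$ of these valuations. We call $J$ \emph{balanced} if
\[
\ord J(x_1,\dots,x_n)\ge\tfrac12\sum_j\bigl(\nu'_j(x_j)+\nu''_j(x_j)\bigr).
\]

\begin{lemma}\label{transfer}
Let $f$ be a linear map between tensor powers of $\cO_K$ which respects the tensor products of the first balls, and also those of the second balls. If $J$ is balanced, then so is $J\circ f$.
\end{lemma}

\begin{proof}
By the theory of elementary divisors, two valuations on a finite dimensional space have a common orthogonal basis. Expand $f(x_1\otimes\dots\otimes x_n)$ in tensor products of such bases. For every term, the sum of the first valuations is at least $\sum\nu'_j(x_j)$, and the sum of the second is at least $\sum\nu''_j(x_j)$.
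\end{proof}

Our main estimate for link invariants is the following.

\begin{Thm}\label{estimate}
Let a bottom tangle consist of arcs $T_1,\dots,T_m$ with zero linking matrix, together with further arcs carrying fixed colors. Let $J$ be the resulting $m$--linear form, and let $\kappa_a$ be the total class of the colored arcs crossing a Seifert surface of $T_a$. Then at every root of unity, and for every $a$,
\[
\ord J(x_1,\dots,x_m)\ \ge\ \nu_{\kappa_a}(x_a)+\tfrac12\sum_{k\ne a}\bigl(\nu(x_k)+\nu_{\kappa_k}(x_k)\bigr).
\]
\end{Thm}

\section{Strategy of the proof of the main theorem}\label{strategy}

\subsection{Splitting of the ring}
For $c$ dividing a power of $b$, let $\cH_{b,c}$ be the completion of $\Z[1/b][s]$ with respect to products of the cyclotomic polynomials $\Phi_{cn}(s)$ with $(n,b)=1$. We say that $\zeta$ \emph{belongs to} $c$ if $\zeta_b$ has order $c$. For such $\zeta$, the substitution $s=\zeta e^{h/2D}$ defines a Taylor expansion $\cH_{b,c}\to A$.

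\begin{lemma}\label{ring}
One has $\cH_b=\prod_c\cH_{b,c}$. Let $\zeta$ run over the roots belonging to $c$.
\begin{itemize}
\item[(a)] An element $f\in\cH_{b,c}$ is divisible by a cyclotomic product $\Psi$ if and only if $\ord_\zeta f\ge\ord_\zeta\Psi$ for all $\zeta$. Hence $f$ is determined by its Taylor expansions, and a sequence converges if all its Taylor expansions do.
\item[(b)] There are units $s_b$ and $(s')^x$, for $x\in\Z[1/b]$, whose expansions are $\zeta_b$ and $(\zeta')^xe^{xh/2D}$. Here $(\zeta')^x$ is taken in the group generated by $\zeta'$.
\item[(c)] If $\Gamma_+(\zeta_b)\ne0$, an element that vanishes at all admissible $\zeta$ is zero.
\end{itemize}
\end{lemma}

By the Chinese remainder theorem, $\Gamma_+(\zeta)=\Gamma_+(\zeta_b)\Gamma_+(\zeta')$. So it is enough to fix $c$ with $\Gamma_+(\zeta_b)\ne0$ and to construct $I_{M,L}$ in $H:=\cH_{b,c}$. Below, $\zeta$ always belongs to $c$. By (c), an element with the required values is unique, and is therefore a topological invariant.

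\subsection{Inverting the Hopf pairing}
Fix $\kappa$ and $0<t\le1$. A linear form $F$ on $\cO_K$ has \emph{type} $t$ if $\ord F\ge(1-t)\nu+t\nu_\kappa$. A linear form $Z$ on $\cO_\kappa\otimes K$ has \emph{type} $t$ if $\ord Z\ge(1-t)\nu+t\nu_*$. The letters $F$ and $Z$ will indicate which definition is meant.

\begin{proposition}\label{pairing}
There are a countable family of cyclotomic products $N_i$ and $\kk$--valued linear forms $e_i$ on $\cO$ and $e'_i$ on $\cO_\kappa$, with $\omega=\sum_i N_i\,e_i\otimes e'_i$, such that the following holds at every root of unity. Put $n_i=\ord N_i$.
\begin{itemize}
\item[(a)] One has $n_i\to\infty$. A form $F$ has type $t$ if and only if $F=\sum c_ie_i$ with $\ord c_i\ge tn_i$. The coefficient $c_i$ is the limit of $F$ along a sequence in $\cO$ which depends neither on $F$ nor on the root. The same holds for $Z=\sum z_ie'_i$, and for multilinear forms.
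\item[(b)] For $F$ of type $1$ and $Z$ of type $1/2$ put $\langle F,Z\rangle=\sum c_iz_i/N_i$. Then $\langle F,\omega(x,\cdot)\rangle=F(x)$. Contracting one argument of an invariant multilinear form with an invariant $Z$ gives an invariant form.
\item[(c)] Suppose in addition that $F$ and $Z$ are invariant, and that $Z(\chi_\mu)\equiv0\pmod h$ for all $\chi_\mu\in\cO_\kappa$. Then $\langle F,Z\rangle\equiv0\pmod h$.
\end{itemize}
\end{proposition}

\subsection{Laplace transform}
Consider a rational surgery on a knot, where the numerator of the coefficient divides a power of $b$. It is equivalent to an integral surgery on the knot together with a chain of unknots attached to it. The linking matrix $B$ of these components is tridiagonal, with entries $1$ next to the diagonal, and $\det B$ is the numerator up to sign.

At an admissible $\zeta$, coloring all these components by $\Omega$ is the same as coloring the $0$--framed knot by a certain element of $R\otimes\C$. Let $\Omega_B$ be this element divided by $F_+^{\sigma_+}F_-^{\sigma_-}a_B(\zeta')$.

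\begin{Thm}\label{Lap}
For every $\kappa\in\Lambda/Y$ there is an invariant $\kk$--linear map $Z_B\colon\cO_\kappa\to H$ which has type $1/2$ at every $\zeta$, and which satisfies
\[
Z_B(\chi_\mu)\equiv\omega(\Omega_B,\chi_\mu)\pmod h\qquad(\chi_\mu\in\cO_\kappa)
\]
at every admissible $\zeta$.
\end{Thm}

\subsection{Definition of the unified invariant: diagonal case}\label{diagcase}
We call $M$ \emph{diagonal} if its linking form is an orthogonal sum of forms on cyclic groups. The next fact is standard.

\begin{lemma}\label{ASL}
A diagonal $M$ is obtained by rational surgery on a link in $S^3$ whose pairwise linking numbers vanish.
\end{lemma}

\begin{proof}
Represent generators of the summands $\Z/n_i$ by knots. After crossing changes, their pairwise rational linking numbers are $0$. The first homology of their exterior is generated by meridians $m_i$ and longitudes $l_i$, which satisfy $n_il_i=a_im_i$ with $(n_i,a_i)=1$. Counting ranks shows that it is the direct sum of one copy of $\Z$ for each boundary torus.

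Fill each torus along a slope that generates its copy of $\Z$. We get an integral homology sphere in which the cores have zero pairwise linking. This homology sphere is given by $\pm1$ surgery on an algebraically split link in $S^3$. Finally, slide the cores over that link until they have zero linking with it.
\end{proof}

Take such a link, with $m$ components and zero framings, and write its union with $L$ as the closure of a bottom tangle. Let $J$ and $\kappa_a$ be as in Theorem \ref{estimate}. Let $\Omega_a$ and $Z_a$ be the color and the form that Theorem \ref{Lap} attaches to the $a$th surgery coefficient and the class $\kappa_a$. Expand
\[
J=\sum_{\bi}c_{\bi}\,e_{i_1}\otimes\dots\otimes e_{i_m},\qquad Z_a=\sum_i z_{a,i}\,e'_i .
\]
By Proposition \ref{pairing}(a) and Lemma \ref{ring}(a), the coefficients are elements of $H$. At every $\zeta$ and for every $a$ they satisfy
\begin{equation}\label{coef}
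\ord c_{\bi}\ge n_{i_a}+\tfrac12\sum_{k\ne a}n_{i_k},\qquad \ord z_{a,i}\ge\tfrac12n_i .
\end{equation}
We define
\[
I_{M,L}:=\sum_{\bi}c_{\bi}\prod_{a=1}^m\frac{z_{a,i_a}}{N_{i_a}} .
\]
By \eqref{coef}, the term with index $\bi$ has order at least $\frac12\max_an_{i_a}$ at every $\zeta$. By Lemma \ref{ring}(a), each term lies in $H$ and the series converges.

Now let $\zeta$ be admissible. The Taylor expansion of $I_{M,L}$ is the contraction of $J$ with $Z_1,\dots,Z_m$. Replace the $Z_a$, one at a time, by the forms $\omega(\Omega_a,\cdot)$, which are also invariant and of type $1/2$. Each step changes the result by $\langle F,Z_a-\omega(\Omega_a,\cdot)\rangle$, where $F$ is $J$ with all other arguments contracted. The form $F$ has type $1$ by \eqref{coef}, and it is invariant by Proposition \ref{pairing}(b). By Proposition \ref{pairing}(c) the change is divisible by $h$. Therefore
\[
\ev_\zeta(I_{M,L})=J(\Omega_1,\dots,\Omega_m)|_{h=0}=\tau'_{M,L}(\zeta).
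\]

\subsection{Lens spaces}
Let $n>0$ divide a power of $b$. For $\mu\in(\rho+\Lambda)\cap X_+$, let $I_\mu\in H$ be the unified invariant of the lens space $L(n,1)$, with a meridian of the surgery curve colored by $V_\mu$.

\begin{lemma}\label{lens}
The ideal generated by the $I_\mu$ contains a cyclotomic product. At each admissible $\zeta$, some $I_\mu$ does not vanish.
\end{lemma}

\subsection{Definition of the unified invariant: general case}
By \cite{Wa,KK}, a linking form is an orthogonal sum of forms on cyclic groups and forms on groups $(\Z/2^k)^2$. Moreover, the sum of a form on $(\Z/2^k)^2$ and a form on $\Z/2^k$ splits into three forms on $\Z/2^k$. Let $N$ be the connected sum of the $L(2^k,1)$ over all $k\geq1$ such that $2^k$ divides $|H_1(M,\Z)|$. Then $M^{\#n}\#N$ is diagonal for all $n\ge0$.

By Lemma \ref{lens}, there are colored links $L_j\subset N$ and elements $u_j\in H$ such that $\sum u_jI_{N,L_j}$ is a cyclotomic product $\Psi$. Put
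\[
f_n=\sum_ju_j\,I_{(M,L)^{\#n}\#(N,L_j)}\in H .
\]
At an admissible root, $f_n$ has the value $(\tau'_{M,L})^n\,\Psi$. So $f_1^n=\Psi^{n-1}f_n$ by Lemma \ref{ring}(c). Hence $n\ord_\zeta f_1\ge(n-1)\ord_\zeta\Psi$ for all $n$ and all $\zeta$. Letting $n$ grow and using Lemma \ref{ring}(a), we see that $\Psi$ divides $f_1$. We set $I_{M,L}:=f_1/\Psi$.

For any colored link $L'\subset N$, Lemma \ref{ring}(c) gives $\Psi\, I_{(M,L)\#(N,L')}=f_1I_{N,L'}$, and so
\[
I_{(M,L)\#(N,L')}=I_{M,L}\,I_{N,L'} .
\]
Given an admissible $\zeta$, use Lemma \ref{lens} to choose $L'$ with $\tau'_{N,L'}(\zeta)\ne0$. Evaluating at $\zeta$ gives $\ev_\zeta(I_{M,L})=\tau'_{M,L}(\zeta)$. This proves Theorem \ref{main}, subject to the results quoted in this section and to Theorem \ref{estimate}.

\section{Cyclotomic completions and the Ohtsuki series}\label{cyc}

The set $\{cn\mid(n,b)=1\}$ is $\Z[1/b]$--connected in the sense of \cite{H1}. Theorems 4.1 and 6.1 of that paper therefore give two facts. An element of $\cH_{b,c}$ is determined by its Taylor expansion at a single root belonging to $c$. It is also determined by its values at the roots of order $cp$, where $p$ runs over an infinite set of primes not dividing $b$.

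\subsection{Proof of Lemma \ref{ring}}
The polynomials $\Phi_{cn}$ with different $c$ generate the unit ideal of $\Z[1/b][s]$. This gives the product decomposition, as in \cite[Section 3]{BBL}. It also shows that the cyclotomic polynomials whose roots do not belong to $c$ are units of $\cH_{b,c}$.

(a) We may assume that all roots of $\Psi$ belong to $c$. Since $\Psi$ is monic, the hypothesis says that $f$ has zero image in $\Z[1/b][s]/(\Psi)$. Multiplication by $\Psi$ identifies $\Z[1/b][s]/(\Psi')$ with $(\Psi)/(\Psi\Psi')$. Passing to the limit over $\Psi'$, we find that $\Psi$ divides $f$.

(b) In each quotient $\Z[1/b][s]/(\Psi)$, the element $s^{cn}-1$ is nilpotent for some $n$ prime to $b$. Modulo this element, $s=s_bs'$, where $s_b$ and $s'$ are powers of $s$ with $s_b^c=(s')^n=1$, and some power of $s'$ is a $b^j$th root of $s'$. Since $b$ and $c$ are invertible, Hensel's lemma lifts $s_b$ uniquely to a $c$th root of $1$, and then lifts each $b^j$th root of $s/s_b$ uniquely. By uniqueness the lifts are compatible and have the stated expansions.

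(c) The roots of order $cp$ are admissible for all large primes $p$. \qed

\subsection{Proof of Corollary \ref{LMO}}
Let $\Lambda=Y$ and $c=1$. If $\zeta$ has large prime order $p$, the Taylor series of $I_M$ in $\Z[1/b][[s-1]]$ converges in $\Z_p[\zeta]$ to $\tau'_M(\zeta)$. By Section \ref{gauss}, this is $\tau_M(\zeta)$ multiplied by $\left(\frac bp\right)^{\operatorname{rank}\g}$. So the series, rewritten in powers of $q-1$, satisfies the congruences that define the perturbative invariant of \cite{Le1}, and it equals that invariant.

By \cite{KLO}, the perturbative invariant is determined by $b$ and the LMO invariant. It determines in turn the component of $I_M$ in $\cH_{b,1}$. If $r$ is odd and prime to $b$, we can choose $\zeta$ with $\zeta^{2D}=\xi$ whose order has the same two properties. Then $\tau_M(\zeta)=a_M(\zeta)\ev_\zeta(I_M)$, and $a_M(\zeta)$ depends on $M$ only through $b$. \qed

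\section{The Hopf pairing}\label{hopf}

\subsection{A diagonal form}

\begin{lemma}\label{smith}
On $\cO\times\cO_\kappa$ one can write $\omega=\sum N_i\,e_i\otimes e'_i$, with cyclotomic products $N_i$, so that:
\begin{itemize}
\item[(a)] each element is killed by almost all $e_i$ (respectively $e'_i$), and only $0$ is killed by all of them;
\item[(b)] for a finite set $P$ of indices, the maps $(e_i)_{i\in P}\colon\cO\to\kk^P$ and $(e'_i)_{i\in P}\colon\cO_\kappa\to\kk^P$ are onto;
\item[(c)] every cyclotomic product divides almost all $N_i$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with one variable. Enumerate $\Z$ as $l_0,l_1,l_2,\ldots=0,1,-1,2,-2,\dots$ and put
\[
p_j(z)=z^{\min(l_0,\dots,l_j)}\prod_{k<j}(z-q^{l_k}).
\]
The exponents of $p_j$ are $l_0,\dots,l_j$, and the coefficient of $z^{l_j}$ is a unit. So $z^{a'}=\sum_j\phi'_j(a')p_j(z)$ with $\phi'_j(a')\in\Z[q^{\pm1}]$. Also $p_j(q^a)=(q;q)_j\,\phi_j(a)$, where $\phi_j(a)$ is a unit times a $q$--binomial coefficient. Hence
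\begin{equation}\label{rank1}
q^{aa'}=\sum_{j\ge0}(q;q)_j\,\phi_j(a)\,\phi'_j(a')\qquad(a,a'\in\Z).
\end{equation}
Both $\phi_j(l_k)$ and $\phi'_j(l_k)$ vanish for $k<j$ and are units for $k=j$.

Let $E^{(m)}$ and $F^{(m)}$ be the divided PBW monomials, indexed by tuples $m=(m_\beta)_{\beta>0}$. Put $q_\beta=q^{\beta^2/2}$ and $N_m=\prod_\beta(q_\beta;q_\beta)_{m_\beta}$. Then $\cR=\Pi\sum_mu_mN_mE^{(m)}\otimes F^{(m)}$, where the $u_m$ are units and $\Pi$ acts on vectors of weights $(\mu,\mu')$ by $q^{(\mu,\mu')/2}$ \cite[Chapters 7, 8]{Ja}. Writing $1_\mu$ for the weight projectors, we get
\begin{equation}\label{mono}
\cR_{21}\cR=\sum_{m,n,\mu,\mu'}N_mN_n\,q^{(\mu,\mu')}\ u\,F^{(m)}1_\mu E^{(n)}\otimes u'\,E^{(m)}1_{\mu'}F^{(n)} .
\end{equation}
Here $u$ and $u'$ are units, $u$ does not depend on $\mu'$, and $u'$ does not depend on $\mu$.

Only one coset $\mu'_0+Y$ of values of $\mu'$ pairs with $\cO_\kappa$. For $\mu=\sum a_k\omega_k$ and $\mu'=\mu'_0+\sum a'_k\alpha_k$, we have $q^{(\mu,\mu')}=q^{(\mu,\mu'_0)}\prod_kq_{\alpha_k}^{a_ka'_k}$. Insert \eqref{rank1} for each $k$. This gives the required expression, with $i=(m,n,(j_k))$ and
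\[
N_i=\pm N_mN_n\prod_k(q_{\alpha_k};q_{\alpha_k})_{j_k}.
\]
Property (c) is clear.

The elements $F^{(m)}1_\mu E^{(n)}$ form a basis of Lusztig's algebra $\dot U$, and so do the $E^{(m)}1_\mu F^{(n)}$ \cite[23.2]{Lu1}. The module $\cO$ is spanned by the forms dual to the canonical basis of $\dot U$, and it is preserved by $S^{\pm1}$ \cite{Lu2}. So an element of $\cO$ vanishes on almost all PBW basis elements. Its values on finitely many of them can be prescribed freely, and it can be taken to vanish on each $1_\lambda\dot U1_{\lambda'}$ that contains none of these. Together with the triangularity of $\phi$ and $\phi'$, this gives (a) and (b).
\end{proof}

\subsection{Proof of Proposition \ref{pairing}}
(a) Lemma \ref{smith}(c) gives $n_i\to\infty$. By Lemmas \ref{smith}(b) and \ref{balls}(b),
\[
\nu_\kappa(x)=\min_i\bigl(n_i+\ord e_i(x)\bigr),\qquad \nu_*(y)=\min_i\bigl(n_i+\ord e'_i(y)\bigr).
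\]
Since $\ord e_i(x)\ge\nu(x)$, a sum $\sum c_ie_i$ with $\ord c_i\ge tn_i$ has type $t$.

Conversely, let $P$ run through an increasing sequence of finite sets that exhausts the indices. For $i\in P$, choose $x^P_i\in\cO$ and $y_i^P\in\cO_\kappa$ with $e_j(x^P_i)=e'_j(y^P_i)=\delta_{ij}$ for all $j\in P$. Let $F$ have type $t$. On the elements of $\cO_A$ killed by all $e_j$ with $j\in P$, the order of $F$ is at least $t\min_{j\notin P}n_j$, which tends to infinity. Hence $c_i=\lim_PF(x_i^P)$ exists, and $\ord c_i\ge tn_i$. The same bound applied to $x-\sum_ie_i(x)x^P_i$ gives $F=\sum c_ie_i$. The argument is the same for $Z$, and applies to a multilinear form in each argument.

(b) The form $\omega(x,\cdot)$ has coefficients $N_ie_i(x)$, so $\langle F,\omega(x,\cdot)\rangle=F(x)$. Likewise $\langle\omega(\cdot,y),Z\rangle=Z(y)$. We record two further facts about forms of type $1$.
\begin{itemize}
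\item[(i)] If $F_n\to F$ pointwise, then $\langle F_n,Z\rangle\to\langle F,Z\rangle$. Indeed, the limit defining $c_i$ is uniform in $F_n$, and the $i$th term of the pairing has order at least $n_i/2$.
\item[(ii)] $F$ is a limit, uniformly on $\cO_A$, of forms $\omega(\cdot,y)$ with $y\in\cO_\kappa\otimes A$. One can take $y=\sum_{i\in P}(c_i/N_i)\,y^P_i$.
\end{itemize}
Let $Z$ be invariant and $u\in U$. The identity $\langle F\circ u,Z\rangle=\varepsilon(u)\langle F,Z\rangle$ holds for $F=\omega(\cdot,y)$, because $\omega$ is invariant. By (i) and (ii) it holds for all $F$ of type $1$. This proves the claim on contractions.

(c) Fix $n$, and use (ii) to choose $y$ with $F\equiv\omega(\cdot,y)\pmod{h^n}$ on $\cO_A$. Evaluate both forms on the diagonal matrix coefficient of the highest weight vector of $V_\lambda$. Only the terms of \eqref{mono} without $E$ and $F$ contribute. So the eigenvalues of $F$ satisfy $F(\lambda)\equiv\psi(q^{-\lambda})$, where $\psi\in A[X]$ is supported in $\kappa$ and does not depend on $\lambda$. Evaluating on $\chi_\lambda$ now gives
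\begin{equation}\label{antisym}
d_\lambda\,\psi(q^{-\lambda})\equiv\omega(\chi_\lambda,y)=\sum_\mu y(\pi_\mu)\,\frac{\delta_\lambda(q^{-\mu})}{\delta(q^{-\mu})}\pmod{h^n}\qquad(\lambda\in X_+),
\end{equation}
where $\pi_\mu$ is the projector onto the $V_\mu$--isotypic part and the sum is finite.

On each coset of $2DrX$, the coefficient of any power of $h$ on either side is a polynomial in $\lambda$. So \eqref{antisym} holds for all $\lambda\in X$. Both $d_\lambda$ and the right hand side are antisymmetric under $W$. Hence \eqref{antisym} stays true when $\psi$ is replaced by its $W$--average $\varphi$, which is an $A$--linear combination of characters in $\cO_\kappa$.

It follows that $\omega(\cdot,\varphi)\to F$ pointwise as $n\to\infty$. By (i), $\langle F,Z\rangle=\lim Z(\varphi)$, and each $Z(\varphi)$ is divisible by $h$. \qed

\section{Laplace transform}\label{laplace}

\subsection{Gaussians}
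Fix a root of unity $\zeta$ and a class $\kappa$. For $\mu\in\rho+\kappa$, let $z(\mu)\in\operatorname{Hom}(X,\C^*)$ be the character $\lambda\mapsto\zeta^{2D(\lambda,\mu)}$. These characters form a finite $W$--stable set.

Suppose $z(\mu+y)=z(\mu)$ with $y=\sum y_k\alpha_k\in Y$. Then $r$ divides each $(y,\omega_k)=y_k\alpha_k^2/2$. Since $\alpha_k^2/2$ divides $(\alpha_k,\alpha_l)$, it follows that $r$ divides $y^2/2$. Thus
\begin{equation}\label{period}
\zeta^{2D(y,X)}=1\qquad\text{and}\qquad\zeta^{Dy^2}=1 .
\end{equation}

An invariant form $Z$ on $\cO_\kappa\otimes K$ is called \emph{Gaussian} if its eigenvalues are
\[
Z(\mu)=e^{th\mu^2}f_{z(\mu)}(h\mu),
\]
where $t\in\C$ and the $f_z(x)$ are formal power series in $x\in X\otimes\C$, with coefficients in $A$, such that $f_{wz}(wx)=f_z(x)$. By \eqref{period}, the twists $\theta^{\pm1}$ are Gaussian.

\begin{lemma}\label{gaussian}
Every Gaussian form has type $1/2$.
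\end{lemma}

\begin{proof}
Type $1/2$ means balanced for the pair $(\nu,\nu_*)$. The form $\omega$ is balanced for this pair in both arguments, because $\ord\omega(x,y)$ is at least $\nu_*(x)+\nu(y)$ and at least $\nu(x)+\nu_*(y)$. From $\cR_{21}\cR=\Delta(\theta)(\theta^{-1}\otimes\theta^{-1})$ we get $\omega\circ\Delta=\theta^{-2}$. By Lemmas \ref{balls}(c) and \ref{transfer}, $\theta^{-2}$ has type $1/2$, and products of forms of type $1/2$ have type $1/2$.

For $\varphi\in R\otimes A$, the form $\omega(\varphi,\cdot)$ has type $1$ and eigenvalues $\varphi(q^{-\mu})$. If $n$ is a positive multiple of the order of $\zeta$, then $\theta_\mu^{-2n}=e^{nh\rho^2}e^{-nh\mu^2}$. So the form with eigenvalues $e^{th\mu^2}\varphi(q^{-\mu})$ has type $1/2$ for infinitely many $t$.

The value of this form on a fixed $y$ is a fixed finite $K$--linear combination of its eigenvalues. Hence each coefficient of this value, as a series in $h$, is a polynomial in $t$. The coefficients below the required order vanish for infinitely many $t$, and so for all $t$.

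Finally, choose an element of $A[X]$ which agrees with the $f_z$ to high order at the finitely many points $z^{-1}$, and average it over $W$. This gives $\varphi\in R\otimes A$ with $\varphi(q^{-\mu})\equiv f_{z(\mu)}(h\mu)$ modulo any given power of $h$. Type $1/2$ is preserved under pointwise limits.
\end{proof}

\subsection{Proof of Theorem \ref{Lap}}
\emph{Part 1: the formula.} Let $B$ have size $p$, with the knot as its first component. For $v\in X^p$ put
\[
G_\eta(v)=\Gamma_+(\eta)^{-\sigma_+}\Gamma_-(\eta)^{-\sigma_-}\Av_{\lambda\in(\rho+\Lambda)^p}\eta^{D(\lambda,B\lambda)+2D(v,\lambda)} .
\]
Before normalization, the color that replaces the chain is the mean of
\[
\chi_{\lambda_1}\prod_{k=1}^p\theta_{\lambda_k}^{B_{kk}}\,\frac{\delta_{\lambda_k}(\xi^{\lambda_{k+1}})}{\delta(\xi^\rho)},\qquad\lambda_{p+1}=\rho .
\]
Pairing with $\chi_\mu$ gives $p+1$ sums over $W$. We absorb $p$ of them by substitutions $\lambda_k\mapsto w\lambda_k$. Using \eqref{Fpm}, we find at an admissible $\zeta$ that
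\begin{equation}\label{chain}
\ev_\zeta\,\omega(\Omega_B,\chi_\mu)=\frac{\pm\zeta^{j}}{a_B(\zeta')\,\delta(\xi^\rho)}\sum_{w\in W}\sgn(w)\,G_\zeta(v_w),\qquad v_w=-\mu\,\be_1+w\rho\,\be_p .
\end{equation}
Here $\be_k$ is the standard basis of $\Z^p$, and the sign and the integer $j$ do not depend on $\zeta$ or $\mu$.

The Chinese remainder theorem gives $G_\zeta=G_{\zeta_b}G_{\zeta'}$. Since $B$ is invertible modulo the order $n$ of $\zeta'$, we can complete the square in $G_{\zeta'}(v_w)$. This moves the range of summation to $B^{-1}(\rho B\mathbf 1+v_w)+\Lambda^p$ modulo $n$, where $\mathbf 1=\sum\be_k$. Now $v_w\equiv\rho(\be_1+\be_p)\pmod{\Lambda^p}$, and $B\mathbf 1+\be_1+\be_p\equiv\operatorname{diag}B\pmod2$. So for even $n$ the new range is the one in \eqref{aM}. For odd $n$, both ranges are $\Lambda^p$ modulo $n$. Therefore
\[
G_{\zeta'}(v_w)=a_B(\zeta')\,(\zeta')^{-D(v_w,B^{-1}v_w)} .
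\]

By Section \ref{gauss}, $G_{\zeta_b}(v)$ is zero or a unit of $\Z[1/b][\zeta_b]$. Substituting $s_b$ for $\zeta_b$ gives an element $g(v)\in H$. We define $Z_B$ by the eigenvalues
\begin{equation}\label{ZB}
Z_B(\mu)=\frac{\pm s^{j}}{\delta(q^\mu)}\sum_{w\in W}\sgn(w)\,g(v_w)\,(s')^{-D(v_w,B^{-1}v_w)} .
\end{equation}
The congruence in Theorem \ref{Lap} follows from \eqref{chain}.

\emph{Part 2: the type.} Let $\zeta$ be any root belonging to $c$, and write $B^{-1}=(\beta_{kl})$. Then
\[
(v_w,B^{-1}v_w)=\beta_{11}\mu^2-2\beta_{1p}(\mu,w\rho)+\beta_{pp}\rho^2 .
\]
By \eqref{period}, which holds for the powers $\zeta_b$ and $\zeta'$ of $\zeta$ as well, the number $G_{\zeta_b}(v_w)(\zeta')^{-D(v_w,B^{-1}v_w)}$ depends only on $z=z(\mu)$ and $w\rho$. Call it $\gamma(z,w\rho)$. It is invariant under the simultaneous action of $W$. Up to a factor in $A$, the Taylor expansion of \eqref{ZB} is
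\[
e^{-\beta_{11}h\mu^2/2}\,\frac{Q_z(x)}{\delta(ze^x)}\bigg|_{x=h\mu},\qquad Q_z(x)=\sum_w\sgn(w)\,\gamma(z,w\rho)\,e^{\beta_{1p}(x,w\rho)} .
\]
One has $Q_{wz}(wx)=\sgn(w)Q_z(x)$.

The denominator is a unit times the product of the linear forms $(\alpha,x)$ over the positive roots with $z(\alpha)=1$. The reflection in such a root fixes $z$, so it changes the sign of $Q_z$. Hence $(\alpha,x)$ divides $Q_z$, and the quotient is a power series. Thus $Z_B$ is Gaussian, and it has type $1/2$ by Lemma \ref{gaussian}.

\emph{Part 3: the values lie in $H$.} For $y\in\cO_\kappa$ we have $Z_B(y)=\sum_\mu y(\pi_\mu)Z_B(\mu)$. Let $\mathfrak p$ be a height one prime of $\kk$ that is not generated by a cyclotomic polynomial. In its residue field $s$ is not a root of unity. So the points $q^{-\mu}$, $\mu\in X_+$, lie in distinct $W$--orbits and are separated by $R$. Hence, on a given lattice, $\pi_\mu$ is a $\kk_{\mathfrak p}$--linear combination of the central elements $\omega(\chi_\lambda,\cdot)$.

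It follows that the denominator of $y(\pi_\mu)$ is a cyclotomic product. Also $\delta(q^\mu)$ is a unit times a cyclotomic product. So $Z_B(y)$ is an element of $H$ divided by a cyclotomic product. By Part 2 it has no poles, and by Lemma \ref{ring}(a) it lies in $H$. \qed

\subsection{Proof of Lemma \ref{lens}}
Take $B=(n)$ and orient the meridian as in the clasp. Then $I_\mu=Z_B(\chi_\mu)$, and so
\begin{equation}\label{Imu}
\delta(q^\rho)\,I_\mu=\pm s^j\sum_w\sgn(w)\,g(w\rho-\mu)\,(s')^{-D(w\rho-\mu)^2/n}.
\end{equation}
The function $\zeta_b^{Dn\lambda^2}$ on $\rho+\Lambda$ is invariant under the radical $\Lambda^\perp$ of $\zeta_b$. Up to non--zero factors, its Fourier coefficients are the $G_{\zeta_b}(v)$ with $v\in\Lambda$. So $g(\rho-\mu_0)$ is a unit for some $\mu_0\in\rho+\Lambda$. Since $g$ is periodic under $cX$, we may take $\mu_0\in X_+$.

Put $\mu=\mu_0+2ck\rho$ with $k\ge0$. Up to a unit, \eqref{Imu} becomes $\sum_wu_wt_w^k$, where $t_w=(s')^{4Dc(w\rho,\rho)/n}$, the $u_w$ do not depend on $k$, and $u_1$ is a unit. Combine these elements using the coefficients of the polynomial $\prod_{w\ne1}(t-t_w)$. We see that the ideal contains $\prod_{w\ne1}(t_1-t_w)$. The factor $t_1-t_w$ divides $s^{4Dc(\rho-w\rho,\rho)}-1$, and this exponent is a positive integer. This proves the first claim.

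At an admissible $\zeta$, formula \eqref{chain} shows that $\ev_\zeta(I_\mu)$ is a non--zero multiple of
\[
\Av_{\lambda\in\rho+\Lambda}\ \zeta^{Dn\lambda^2}\,\delta(\xi^\lambda)\,\xi^{-(\mu,\lambda)} .
\]
For $\mu\in\rho+\Lambda$, these are the Fourier coefficients of $\zeta^{Dn\lambda^2}\delta(\xi^\lambda)\xi^{-(\rho,\lambda)}$. That function is invariant under the radical of $\zeta$ and does not vanish at $\lambda=\rho$. So some coefficient is non--zero. By antisymmetry in $\mu$, we can find one with $\mu\in X_+$. \qed

\begin{remark}\label{sharp}
For $c=1$ and $\mu=\rho$, formula \eqref{Imu} shows that $I_{L(n,1)}$ has the value $\pm n^{-\#\{\alpha>0\}}$ at $s=1$. So every prime divisor of $b$ must be inverted in Theorem \ref{main}.

If $\Lambda=Y$, then admissibility and $\tau_{M,L}(\zeta)$ depend only on $\xi$ \cite{Le1}. Also $a_M(\zeta')$ is $(\zeta')^k$ times a function of $\xi$, for a fixed integer $k$. Write $(s')^kI_{M,L}=\sum_{0\le l<2D}s^lI_l$ with $I_l\in\varprojlim\Z[1/b][q]/((q;q)_n)$. Averaging over the $2D$ choices of $\zeta$ shows that $I_0$ has the same admissible values as this sum. So the projective invariant can be taken in the ring $\mathcal S_b$ of \cite{BBL}.
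\end{remark}

\section{Integrality for all closed 3--manifolds}\label{openbook}

This section proves Theorem \ref{integral}, independently of Theorem \ref{main}. Modularization does not change $\tau$ \cite{Br}, so we can use the TQFT of a modular category \cite{Tu,BK}. Recall that in such a category the twists and $F_\pm/\mathcal D$ are roots of unity, and the dimensions $d_i$ of the simple objects are algebraic integers. We work over a sufficiently large number field $E$ with ring of integers $O$.

\subsection{A trace formula}
By \cite{My}, $M$ has an open book decomposition whose page $\Sigma$ has connected boundary. Write its monodromy as a product of Dehn twists along curves $\gamma_1,\dots,\gamma_n$. The complement of a thickened page $\Sigma\times[0,1]$ is a handlebody, so $L$ can be isotoped into this thickened page.

Let $\cA$ be the $O$--algebra spanned by colored framed links in $\Sigma\times[0,1]$, with stacking as its product. Let $M_0$ be the open book with page $\Sigma$ and trivial monodromy, and put $t(x)=\tau_{M_0,x}(\zeta)$ for $x\in\cA\otimes E$. Link invariants in $S^3$ lie in $\Z[\zeta]$, and $M_0$ is a fixed manifold. So the values of $t$ on $\cA$ have a common denominator.

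Let $T_k\in\cA\otimes E$ be the curve $\gamma_k$ colored by $\Omega/F_\pm$, with the framing $\pm1$ relative to $\Sigma$ for which surgery produces the $k$th twist. Up to a root of unity,
\begin{equation}\label{tauT}
\tau_{M,L}(\zeta)=t(T_1\cdots T_n\,L).
\end{equation}

Cap $\Sigma$ with a disk to get $\hat\Sigma$, and let $\mathcal V_i$ be the state space of $\hat\Sigma$ with the center of the disk colored by the simple object $i$. The algebra $\cA$ acts on $\mathcal V_i$. The manifold $M_0$ is obtained from $\hat\Sigma\times S^1$ by surgery along the circle through the marked point. So the trace formula of the TQFT gives, up to a fixed root of unity,
\[
t(x)=\sum_id_i\tr(x\mid\mathcal V_i)=\sum_\pi m_\pi\tr\pi(x).
\]
Here $\pi$ runs over distinct absolutely irreducible composition factors of the $\mathcal V_i$, and $m_\pi\in O$. We discard those with $m_\pi=0$.

\subsection{Proof of Theorem \ref{integral}}
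By the density theorem, $\cA\otimes E$ maps onto $\bigoplus_\pi\operatorname{End}(\pi)$. The bilinear form $t(xy)$ is non--degenerate on this algebra, and has bounded denominators on the image of $\cA$. Hence each $\pi(\cA)$ is a finitely generated $O$--module that spans $\operatorname{End}(\pi)$.

On $\mathcal V_i$, the element $T_k$ acts as the Dehn twist, up to a root of unity. So its eigenvalues are roots of unity, and conjugation by it sends each link to its image under the twist. Therefore $P=\pi(T_1\cdots T_n)$ normalizes $\pi(\cA)$, and $\det P$ is a root of unity.

Let $p_1,\dots,p_l$ be the eigenvalues of $P$. The ratios $p_j/p_k$ are the eigenvalues of conjugation by $P$, which preserves $\pi(\cA)$. So they are algebraic integers, and so is $p_j^{\,l}=\det P\prod_k(p_j/p_k)$. Thus $P$ is integral over $O$.

It follows that the ring $\sum_{k\ge0}\pi(\cA)P^k$ is a finitely generated $O$--module. It contains $P\pi(L)$, whose trace is therefore an algebraic integer. By \eqref{tauT}, so is $\tau_{M,L}(\zeta)$. \qed

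\appendix
\section{Proof of Theorem \ref{estimate}}

\subsection{Band presentations}
A \emph{piece} is a Borromean bottom tangle, a clasp of either sign, or a curl (a trivial arc with framing $\pm1$). Its arcs are called \emph{legs}. A \emph{band presentation} of a bottom tangle $T$ consists of pieces in disjoint balls and, for each arc of $T$, a tree of bands joining the ends of that arc to some of the legs. The bands may be knotted and twisted, and may pass through one another.

\begin{lemma}\label{bands}
Every bottom tangle has a band presentation in which clasps join only distinct arcs with non--zero linking number, and curls lie only on arcs with non--zero framing.
\end{lemma}

\begin{proof}
For zero linking matrix, \cite[Corollary 9.13]{H2} provides a band presentation with Borromean pieces only. A general tangle arises from such a tangle by adding clasps and curls of the allowed kinds along thin bands. These bands can be pushed out of the balls of earlier pieces, because the arcs in each ball are parallel to its boundary.
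\end{proof}

Given a band presentation, $J_T$ is the product of the forms of the pieces, composed with the morphism $f$ defined by the bands. Each band is a strand colored by $\cO_K$. A branching is $\Delta$, and a free end is the counit $\omega(\cdot,1)$. Where one band passes through another, we apply $\Delta$ to the pierced band and let one factor encircle the piercing band.

Assign a ball to every band, compatibly with Lemma \ref{balls}(c) at the branchings, and with a ball contained in $\B(\nu_0)$ at each free end. We claim that $f$ respects the tensor products of these balls. Every band now carries lattices of class $0$, so crossings, twists, maxima and minima are integral. Every ball $\B$ satisfies $\Delta\B\subset\B(\nu_0)\otimes\B$, so the piercings are integral by Lemma \ref{balls}(b). This proves the claim. By Lemma \ref{transfer}, $J_T$ is therefore balanced as soon as all its pieces are.

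\subsection{The commutator}
The boundary of a disk with two interlaced bands defines a morphism
\[
C\colon\cO\to\cO_0\otimes\cO_0 ,
\]
whose factors correspond to the cores of the bands. They have class $0$ because the two edges of a band run in opposite directions.

\begin{lemma}\label{comm}
The element $C(x)$ is a sum of terms $x'\otimes x''$ with
\[
\tfrac12\bigl(\nu(x')+\nu_*(x')+\nu(x'')+\nu_*(x'')\bigr)\ge\nu_0(x).
\]
\end{lemma}

\begin{proof}
We may assume $\nu_0(x)=0$. We first show that $C(x)\in\B(\nu)\otimes\B(\nu_*)$. For this, let the second band encircle a lattice $E$ of an arbitrary class $\kappa$. We must see that the result is integral.

The disk together with the second band is now an annulus. Each of its two boundary circles encircles $E$ once, in opposite directions, and the first band joins the two circles. So the resulting morphism applies $\Delta$ to $x$, sends one factor along the first band, and lets both factors encircle $E$. By Lemma \ref{balls}(c), $\Delta x\in\B(\nu_{\pm\kappa})\otimes\B(\nu_{\mp\kappa})$, so both encirclings are integral. The first band contributes matrix coefficients of a lattice inside one of these balls, and these lie in $\cO_A$. This proves the claim.

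Exchanging the roles of the bands gives $C(x)\in\B(\nu_*)\otimes\B(\nu)$. Now expand $C(x)$ in bases that are orthogonal for both $\nu$ and $\nu_*$, and add the two inequalities satisfied by each term.
\end{proof}

\subsection{Proof of the estimate}
The arc $T_a$ bounds a Seifert surface disjoint from the $T_k$ with $k\ne a$, and its framing is the surface framing. View this surface as a disk with $n$ pairs of interlaced bands, which the colored arcs meet only in $l$ points of the disk. Then $T_a$ is the product of $n$ commutators and $l$ \emph{lassos}. A lasso is a thin band ending in a small circle around a colored arc.

Let $T'$ be the bottom tangle formed by the lassos, the $2n$ cores of the bands, the $T_k$ with $k\neq a$, and the colored arcs. The form $J$ is obtained from $J_{T'}$ by applying an iterated coproduct to $x_a$, and then $C$ to $n$ of the factors.

Let $\gamma_1,\dots,\gamma_l$ be the signed classes encircled by the lassos, so that $\sum\gamma_j=\kappa_a$. The iterated coproduct maps $\B(\nu_{\kappa_a})$ into $\bigotimes_j\B(\nu_{\gamma_j})\otimes\B(\nu_0)^{\otimes n}$. By Lemma \ref{comm}, it suffices to show that $J_{T'}$ is balanced for the following pairs.
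\[
\begin{array}{l|l|l}
\text{arc}&\text{argument in}&\text{pair}\\ \hline
T_k,\ k\ne a&\cO&(\nu,\nu_{\kappa_k})\\
\text{core}&\cO_0&(\nu,\nu_*)\\
\text{colored arc of class }\gamma&\cO_\gamma&(\nu,\nu)\\
j\text{th lasso}&\cO&(\nu_{\gamma_j},\nu_{\gamma_j})
\end{array}
\]

Apply Lemma \ref{bands} to $T'$ without its lassos, and then add each lasso as one more clasp. Legs on cores, colored arcs and lassos keep the pair of their arc. A leg on $T_k$ receives $(\nu,\nu_{\pm\gamma})$ if it is clasped with a colored arc of class $\gamma$, with the sign of the clasp, and $(\nu,\nu_0)$ otherwise. These classes add up to $\kappa_k$, so the assignment is compatible with Lemma \ref{balls}(c). It remains to check that every piece is balanced.

\emph{Borromean pieces.} Any two legs bound disjoint disks, and the third leg crosses each disk with algebraic intersection number $0$. By Lemma \ref{balls}(b), the order of the form at $(x,y,z)$ is at least $\nu_0(x)+\nu_0(y)+\nu(z)$, and the same holds after permuting the legs. The mean of the three bounds is the sum of $\frac13\nu+\frac23\nu_0$ over the legs. Since $\nu\le\nu_*\le\nu_0$, the piece is balanced.

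\emph{Clasps.} No clasp joins two of the arcs $T_k$. If one leg $y$ lies on a colored arc of class $\gamma$, the order is at least $\nu_{\pm\gamma}(x)+\nu(y)$, which is enough for every kind of second leg $x$. Otherwise one leg $y$ lies on a core, and the other leg $x$ lies on a core or on some $T_k$. Then the order is at least $\nu_0(x)+\nu(y)$ and at least $\nu(x)+\nu_*(y)$. The mean of these two bounds is enough.

\emph{Curls.} These lie only on colored arcs and on cores. On a colored arc we need only that the twist is integral. On a core we use Lemma \ref{gaussian}.

This completes the proof of Theorem \ref{estimate}. \qed

\end{document}
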